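\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,cite}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\A}{\mathfrak A}
\newcommand{\hil}{\mathcal H}
\newcommand{\D}{\mathcal D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\out}{\mathrm{out}}
\newcommand{\inc}{\mathrm{in}}
\newcommand{\cc}{\mathrm c}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\begin{document}
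\title{Particles and two-particle asymptotic completeness in gapped quantum spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an arbitrary translation invariant spin chain with a finite range interaction, a unique translation invariant ground state and a spectral gap. We show that finitely many particle detectors register all excitations of bounded energy, with an efficiency bounded away from zero. It follows that outside the two-particle continuum the excitation spectrum consists of isolated analytic bands of finite multiplicity. In particular, every such chain has a particle. Outside the three-particle continuum the Haag--Ruelle scattering theory of these particles is asymptotically complete. Neither a small parameter nor integrability is needed, and the AKLT chain is an example.
\end{abstract}

\noindent{\small{\bf Keywords:} quantum spin chains, quasi-particles, asymptotic completeness.}

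\section{Introduction}

The low-lying excitations of a gapped quantum spin chain are usually described as particles. This picture underlies Haldane's prediction of a massive magnon \cite{Hal83}, and many of its consequences are theorems: an isolated band of the energy-momentum spectrum is created from the ground state by almost local operators \cite{HM13}, it has a Haag--Ruelle scattering theory \cite{BDN16}, and suitable products of particle detectors converge \cite{Dy18}. In all these works, however, the band is an assumption. To our knowledge its existence has been proved only in solvable models and in perturbative regimes, see e.g.\ \cite{Po93,Ya04}. Two-particle asymptotic completeness is likewise known only in special cases, such as the Heisenberg ferromagnet \cite{GS97} and certain Euclidean lattice field theories \cite{AB01}. Even for the AKLT chain, whose gap was established in \cite{AKLT88}, we know of no proof that the excitation spectrum begins with a band rather than with a continuum. In this paper we derive both properties from the gap, for every chain with a unique translation invariant ground state.

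Our route is suggested by the work of Dybalski and Tanimoto on infraparticles in conformal field theory \cite{DT13}. They express completeness in terms of Araki--Haag detectors \cite{AH67}, built from operators which lower the energy by at least a prescribed amount. They prove it by combining a bound of Buchholz \cite{Bu90} with the observation that a vector annihilated by all such operators carries no energy above the threshold. In a chiral theory this qualitative statement suffices, because the detectors are conserved. In a spin chain they are not, and a state might become less and less visible as time goes on. We therefore prove a uniform version: a fixed finite family of detectors, with threshold as close to the gap as we please, responds to every excited state of bounded energy at a rate bounded from below. Applied once, this inequality gives the particles. Applied twice, it gives two-particle completeness. That the detectability of all states is the missing step towards two-particle completeness was pointed out, for relativistic theories, by Kruse \cite{Kr24}, following the analysis of pairs of detectors by Dybalski and G\'erard \cite{DG14}.

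To construct the detectors we exchange a piece of the chain with the same piece of a second copy, prepared in the ground state. Flips between two copies of a system go back to \cite{DL84,Sch96} and are used in the classification of one-dimensional phases \cite{KSY21}. They are available here thanks to the area law of Hastings \cite{Ha07} and the resulting split property, due to Matsui \cite{Ma13}. We smear the flips in time, as is done for energy densities in \cite{Ki06}. The last part of the argument is the method of Enss \cite{En78}.

The paper is organized as follows. Section~\ref{framework} describes the class of chains and introduces uniform detectability (Definition~\ref{def-det}). In Section~\ref{chains} we show that every chain in this class has this property (Theorem~\ref{thm-det}). Section~\ref{bands} deduces the existence and analyticity of the bands (Theorem~\ref{thm-bands}), and Section~\ref{scattering} proves two-particle asymptotic completeness (Theorem~\ref{thm-ac}). Three auxiliary lemmas are proved in the Appendix. We make no claim about the scattering of three or more particles, or about higher dimensions.

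\section{The concept of uniform detectability}\label{framework}

This section sets up the models, collects the tools from harmonic analysis that we need, and states the property on which the rest of the paper is based. Let $\A$ be the quasilocal algebra of a chain of finite-level systems, with at least two levels per site, and let $\A(I)$ be the subalgebra of the sites in $I\subset\R$. A self-adjoint local element $h$ defines a dynamics, with formal Hamiltonian $\sum_x h(x)$. We write $A(t,x)$ for the translate of $A$ by $(t,x)\in\R\times\Z$, and $A(x)=A(0,x)$. A state $\varphi$ is a ground state if $\sum_x\varphi(A^*[h(x),A])\ge0$ for all local $A$.

\begin{definition}\label{def-chain}
The pair $(\A,h)$ is called a gapped chain if the following conditions hold:
\begin{enumerate}
\item (uniqueness) There is exactly one translation invariant ground state $\omega$.
\item (gap) Let $(\hil,\Om)$ be the GNS representation of $\omega$, and let $U(t,x)=e^{i(Ht-Px)}$ be the unitaries which implement the translations and fix $\Om$. Then $\ker H=\C\Om$ and $m:=\inf(\sigma(H)\setminus\{0\})>0$.
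\end{enumerate}
\end{definition}

The translation invariant ground states are the minimizers of the energy per site \cite[Theorem 6.2.58]{BR}. Both conditions therefore hold for the AKLT chain \cite{AKLT88} and for the parent Hamiltonians of injective matrix product states \cite{FNW92}. The second condition implies that $\omega$ is pure. We identify $\A$ with its image in $B(\hil)$.

Let $E(\,\cdot\,)$ be the spectral measure of $U$ on the cylinder $\Gamma=\R\times\T$, with points $s=(\la,p)$, and let $\hil_\La$ be the subspace of energy at most $\La$. We denote by $\Si$ the spectrum of $U$ with the point $0$ removed. The sets
\[
\Si_2=\Si+\Si,\qquad \Si_3=\Si+\Si+\Si
\]
are the two- and three-particle continua. They are closed, and their energies are at least $2m$ and $3m$, respectively.

Put $d_r(A)=\dist(A,\A([-r,r]))$. An operator $A\in\A$ is almost local if all the norms $\|A\|_n=\|A\|+\sup_{r\ge1}r^nd_r(A)$ are finite. These operators form a $*$-algebra, and
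\begin{gather}
\|A(t,x)\|_n\le C_n(1+|t|+|x|)^n\|A\|_n,\label{LR}\\
\|A\|_n\le2\|A\|^{1/2}\|A\|_{2n}^{1/2},\qquad \sum_x\|[A^*,A(x)]\|\le C\|A\|_2^2.\label{interp}
\end{gather}
The first estimate follows from the Lieb--Robinson bound \cite{LR72,NS06}, and the other two from the definition. By \eqref{interp}, an almost local operator can be approximated by local ones in each norm $\|\cdot\|_n$.

For $\chi\in C_c^\infty(\Gamma)$ let $\check\chi$ be the rapidly decreasing function with $\sum_x\int dt\,\check\chi(t,x)e^{i(\la t-px)}=\chi(\la,p)$, and put
\[
A_\chi=\sum_x\int dt\,\check\chi(t,x)A(t,x).
\]
Then $A_\chi\Om=\chi(H,P)A\Om$ and $\|A_\chi\|_n\le C_{n,\chi}\|A\|_n$. The \emph{transfer} (Arveson spectrum) of $A$ is the smallest closed set $\Delta\subset\Gamma$ such that $A_\chi=0$ whenever $\supp\chi\cap\Delta=\emptyset$. The operator $A$ maps $E(\Delta')\hil$ into $E(\overline{\Delta'+\Delta})\hil$, and the transfer of $A_\chi$ lies in $\Delta\cap\supp\chi$; see \cite{BDN16}. We will use the following result, whose proof applies to sums just as to integrals.

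\begin{theorem}[{\cite[Lemma 2.2]{Bu90}}]\label{thm-bu}
Let $B$ be almost local, with transfer in $\{\la\le-\delta\}$, $\delta>0$. Then for $\Psi\in\hil_\La$
\[
\sum_x\|B(x)\Psi\|^2\le\frac\La\delta\,\|\Psi\|^2\sum_x\|[B^*,B(x)]\|.
\]
\end{theorem}

If $A$ is almost local and $A^*\Om=0$, then $(A\Om|A(x)\Om)=\omega([A^*,A(x)])$ is summable in $x$. Such vectors $A\Om$ are total in $\Om^\perp$, since $A_\chi$ qualifies whenever $\chi$ is supported at positive energies. As in \cite[Lemma 4.2]{DT13}, it follows that $P$ has absolutely continuous spectrum on $\Om^\perp$. Thus
\[
\Om^\perp=\int_\T^\oplus\hil(p)\,\frac{dp}{2\pi},\qquad H|_{\Om^\perp}=\int_\T^\oplus H(p)\,\frac{dp}{2\pi}.
\]
Let $E_p$ be the spectral measure of $H(p)$. For $A\in\A$ let $\phi_A(p)$ be the components of $A\Om-\omega(A)\Om$. Parseval's identity and \eqref{interp} give, for $\Psi\perp\Om$,
\begin{gather}
\sum_x|(A(x)\Om|\Psi)|^2=\int_\T|(\phi_A(p)|\Psi(p))|^2\,\frac{dp}{2\pi},\label{parseval}\\
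\|\phi_A(p)\|\le C\|A\|_2\quad\text{for a.e.\ $p$, if }A^*\Om=0.\label{bessel}
\end{gather}

The observable $Q(B)=\sum_x(B^*B)(x)$, with $B$ as in Theorem~\ref{thm-bu}, is a particle detector. That theorem bounds its counting rate from above. We are interested in a bound from below.

\begin{definition}\label{def-det}
Suppose that for any $\La>0$ and $0<\eps<m$ there are finitely many almost local operators $B_i$ and points $s_i\in\Si$ such that the transfer of $B_i$ lies within distance $\eps$ of $-s_i$, and
\begin{equation}\label{det}
\|\Psi\|^2\le\sum_i\sum_x\|B_i(x)\Psi\|^2\qquad\text{for all }\Psi\in\hil_\La,\ \Psi\perp\Om.
\end{equation}
Then we say that the excitations of the chain are uniformly detectable.
\end{definition}

The subspace in \eqref{det} is invariant under time evolution. Hence the inequality passes to all joint weak limit points of the detectors $Q(B_i)(t)$ as $t\to\infty$, compressed to this subspace, and their ranges span it. This is the counterpart of the generalized asymptotic completeness of \cite{DT13}.

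\section{Chains with a unique ground state}\label{chains}

Here we show that the excitations of every gapped chain are uniformly detectable. We start from the split property.

\begin{theorem}[\cite{Ha07,Ma13}]\label{thm-split}
Let $\omega$ be a ground state of a translation invariant finite range interaction on a chain, which satisfies condition 2 of Definition~\ref{def-chain}. Then $\A((-\infty,0])''$ is a type I factor.
\end{theorem}

Thus $\hil=\hil_-\otimes\hil_+$, where the two factors carry the sites $x\le0$ and $x>0$. Consider two independent copies of the chain, and mark the objects of this doubled chain with a hat:
\[
\hat\A=\A\otimes\A,\qquad \hat\hil=\hil\otimes\hil,\qquad \hat\Om=\Om\otimes\Om,\qquad \hat U=U\otimes U.
\]
The doubled chain satisfies condition 2 with the same $m$. We define the isometry $\iota\Psi=\Psi\otimes\Om$. The map $V\mapsto\iota^*V\iota$ is a contraction from $\hat\A(I)$ to $\A(I)$ and commutes with translations.

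Let $S$ be the unitary on $\hat\hil$ which flips the two factors $\hil_-$. Its translate $S(y)$ exchanges the two copies at the sites $x\le y$, and $S(a)S(b)$ is the local unitary which exchanges them at the sites between $a$ and $b$. If $\rho$ is the reduced density matrix of $\Om$ on $\hil_-$, then
\[
\kappa:=(\hat\Om|S\hat\Om)=\Tr\rho^2>0.
\]
Fix $0<\eta<m$ and a real even function $\chi\in C_c^\infty(\Gamma)$, supported within distance $\eta$ of $0$, with $\chi(0)=1$. We put
\[
T=\kappa^{-1}S_\chi .
\]
Then $T=T^*$, the transfer of $T$ lies within $\eta$ of $0$, and $T\hat\Om=\hat\Om$ by the gap. By Lemma~\ref{lem-flip}, $T=Sw$ with $w\in\hat\A$ almost local. Constants in this section may depend on $T$. For $a,b\in\Z$ define
\[
W_{a,b}=T(a)T(b),\qquad \Pi_{a,b}=\iota^*W_{a,b}\iota.
\]
Roughly speaking, $W_{a,b}$ moves the excitations in $[a,b]$ to the other copy, and $\Pi_{a,b}$ tests whether there are none.

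\begin{lemma}\label{lem-pi}
The operator $\Pi_{a,b}$ and its adjoint fix $\Om$. The transfers of $W_{a,b}$ and $\Pi_{a,b}$ lie within $2\eta$ of $0$. Moreover, for all $n$ and $r,r'\ge1$:
\begin{enumerate}
\item[(a)] If $|a|,|b|\le r$, then $W_{a,b}\in\hat\A$ and $d_{r+r'}(\Pi_{a,b})\le d_{r+r'}(W_{a,b})\le C_nr'^{-n}$.
\item[(b)] Let $a\le-2r$, $b\ge2r$ and $A\in\A$. If $A\Om=0$, then
\[
\|A\Pi_{a,b}\|\le C_n\big(d_r(A)+r^{-n}\|A\|\big).
\]
If $A^*\Om=0$, the same bound holds for $\|\Pi_{a,b}A\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two statements follow from the properties of $T$. For (a) write
\[
W_{a,b}=S(a)S(b)\cdot S(b)w(a)S(b)\cdot w(b),
\]
and note that conjugation with $S(b)$ preserves each $\hat\A(I)$.

For (b) approximate $A$ in $\A([-r,r])$, and approximate $w(a)$, $w(b)$ by operators localized within distance $r/2$ of $a$ and $b$. On $[-r,r]$ the flip $S(a)$ acts trivially, while $S(b)$ exchanges the copies. Hence, up to errors of the stated size,
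\[
(A\otimes1)W_{a,b}\approx W_{a,b}(1\otimes A),\qquad W_{a,b}(A\otimes1)\approx(1\otimes A)W_{a,b}.
\]
Now apply $\iota^*(\,\cdot\,)\iota$. We have $(1\otimes A)\iota=0$ if $A\Om=0$, and $\iota^*(1\otimes A)=0$ if $A^*\Om=0$.
\end{proof}

The operator $T$ is not unitary. The next lemma shows that it is nevertheless bounded below on average. This is the only place where we use the uniqueness of the ground state.

\begin{lemma}\label{lem-avg}
For any $\La$ there is $\ell\in\mathbb N$ such that, for all $y_0\in\Z$ and all $\Phi\in\hat\hil$ of energy at most $\La$,
\[
\|\Phi\|^2\le\frac2\ell\sum_{y=y_0+1}^{y_0+\ell}\|T(y)\Phi\|^2.
\]
\end{lemma}

\begin{proof}
By translation invariance we may take $y_0=0$. Suppose that for every $\ell$ the inequality fails for a unit vector $\Phi_\ell$. Let $\varphi$ be a weak$^*$ limit point of the states
\[
V\mapsto\frac1\ell\sum_{y=1}^\ell(\Phi_\ell|V(y)\Phi_\ell)
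\]
on $\hat\A$. Then $\varphi$ is translation invariant and $\varphi(T^2)\le1/2$.

By Theorem~\ref{thm-bu}, the restriction of $\varphi$ to either copy vanishes on $B^*B$ for every almost local $B$ with transfer in a half-cylinder $\{\la\le-\delta\}$. This property characterizes ground states \cite[Proposition 5.3.19]{BR}. Thus both restrictions equal $\omega$. Since $\omega$ is pure, $\varphi=\omega\otimes\omega$. But then $\varphi(T^2)=\|T\hat\Om\|^2=1$, a contradiction.
\end{proof}

Let $\D$ be the set of vectors $A\Om$ with $A$ almost local. For $\Psi\in\D$ and an almost local $Y$ with $Y\Om=0$ we put
\[
\nu(Y)=\Big(\sum_x\|Y(x)\Psi\|^2\Big)^{1/2}.
\]
This is finite, since $Y(x)A\Om=[Y(x),A]\Om$. We now show that finitely many of the operators
\[
X_j=1-\Pi_j,\qquad \Pi_j:=\Pi_{-4^j,4^j},\qquad j\ge1,
\]
control all local deviations from the ground state.

\begin{lemma}\label{lem-dom}
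There are $j_0$, $n$ and $C$ with the following property. Let $\Psi\in\D$ and $\mu=\sum_{j\le j_0}\nu(X_j)^2$. Then every almost local $A$ with $A\Om=A^*\Om=0$ satisfies
\[
\sum_x|(\Psi|A(x)\Psi)|\le C\|A\|_n\,\mu.
\]
\end{lemma}

\begin{proof}
Put $c=\|T\|^2\ge1$, $G_1=1$ and $G_j=\Pi_1\cdots\Pi_{j-1}$. Then $\|G_j\|\le c^j$, $AG_j\Om=0$ and
\begin{equation}\label{tele}
\sum_{i\le j}G_iX_i=1-G_{j+1}.
\end{equation}
Let $r=4^j/2$. Lemma~\ref{lem-pi}(a), applied to each factor of $G_j$ with $r'=r/2$, gives $d_r(AG_j)\le C_njc^jr^{-n}\|A\|_n$. By Lemma~\ref{lem-pi}(b), $AG_{j+1}=(AG_j)\Pi_j$ has norm at most $C_njc^j4^{-jn}\|A\|_n$. We fix $n$ with $4^n\ge128c^2$. Then $\|AG_j\|\le C(64c)^{-j}\|A\|_n$ for all $j$, and the same holds for $A^*$. Consequently
\[
\|G_i^*AG_j\|\le Cc^{\min(i,j)}(64c)^{-\max(i,j)}\|A\|_n\le C8^{-i-j}\|A\|_n.
\]
By \eqref{tele}, $A=\sum_{i,j}X_i^*(G_i^*AG_j)X_j$, with convergence in norm. The Cauchy--Schwarz inequality now yields
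\begin{equation}\label{dom1}
\sum_x|(\Psi|A(x)\Psi)|\le C\|A\|_n\,\sigma^2,\qquad \sigma:=\sum_{j\ge1}8^{-j}\nu(X_j).
\end{equation}

It remains to bound $\sigma$ by finitely many of its terms. The operator
\[
N=\iota^*\big((T(1)-T)^2+(T^2-1)^2\big)\iota
\]
is positive and almost local, and $N\Om=0$. For $r=4^j$ we have
\[
W_{-r,r}-1=T(-r)\sum_{y=-r}^{r-1}\big(T(y+1)-T(y)\big)+\big(T(-r)^2-1\big).
\]
Hence $\|X_j\Phi\|\le C\sum_{|y|\le r}(\Phi|N(y)\Phi)^{1/2}$ for every $\Phi\in\hil$. Applying this to the translates of $\Psi$ and using Minkowski's inequality, we get
\[
\nu(X_j)\le C4^j\Big(\sum_x(\Psi|N(x)\Psi)\Big)^{1/2}.
\]
The last sum is finite for $\Psi\in\D$, so $\sigma<\infty$. By \eqref{dom1} with $A=N$ we obtain $\nu(X_j)\le C4^j\sigma$, with $C$ independent of $j$ and $\Psi$. We can therefore choose $j_0$, independently of $\Psi$, such that the terms with $j>j_0$ contribute at most $\sigma/2$ to $\sigma$. Then $\sigma^2\le C\mu$.
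\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{thm-det}
The excitations of any gapped chain are uniformly detectable in the sense of Definition~\ref{def-det}.
\end{theorem}

\begin{proof}
Given $\La$ and $\eps$, construct $T$ with $\eta=\eps/5$. Let $\Psi\in\D\cap\hil_{\La+1}$ be orthogonal to $\Om$, and let $j_0,n,\mu$ be as in Lemma~\ref{lem-dom}. All operators and constants chosen below are independent of $\Psi$.

\emph{Step 1: $\|\Psi\|^2\le C\mu$.} The operator $\tilde h=h_\chi-\omega(h)$ is self-adjoint and almost local, and $\tilde h\Om=0$ by the gap. For almost local $A$ we have $\sum_x[h(t,x),A]=[H,A]$ for every $t$. By \eqref{LR} the sum converges absolutely, with a polynomial bound in $t$. Since $\chi(0)=1$, it follows that $HA\Om=\sum_x\tilde h(x)A\Om$. Lemma~\ref{lem-dom} gives
\[
m\|\Psi\|^2\le(\Psi|H\Psi)=\sum_x(\Psi|\tilde h(x)\Psi)\le C\mu.
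\]

\emph{Step 2: cutting out an interval.} Let $X$ be one of $X_1,\dots,X_{j_0}$. The vectors $\iota X\Psi$ and $T(b)\iota X\Psi$ have energy at most $\La+1+3\eta$. Choose $\ell$ for this energy bound as in Lemma~\ref{lem-avg}, and apply that lemma twice. For any $L\in\mathbb N$ we obtain
\begin{equation}\label{cut}
\|X\Psi\|^2\le\frac4{\ell^2}\sum_{-L-\ell<a\le-L}\ \ \sum_{L\le b<L+\ell}\|V_{a,b}\,\iota\Psi\|^2,\qquad V_{a,b}=W_{a,b}(X\otimes1).
\end{equation}
The same inequality holds for all translates of $\Psi$, and $\ell$ does not depend on $L$. Each $V=V_{a,b}$ is almost local, annihilates $\hat\Om$, and has transfer within $4\eta$ of $0$.

We now measure the second copy. Let $Q_r$ be the projection onto the finite-dimensional space $\A([-r,r])\Om$, and let $\Om,\Phi_1,\Phi_2,\dots$ be an orthonormal basis of this space. Write $\iota_\Phi\Psi=\Psi\otimes\Phi$. Then
\begin{equation}\label{three}
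\iota^*V^*V\iota=Y+\sum_kB_k^*B_k+Y_r',
\end{equation}
where
\[
Y=(\Pi_{a,b}X)^*\Pi_{a,b}X,\qquad B_k=\iota_{\Phi_k}^*V\iota,\qquad Y_r'=\iota^*V^*\big(1\otimes(1-Q_r)\big)V\iota.
\]
A local element of $\hat\A$ is a finite sum of elementary tensors. Replacing $V$ by its local approximants, we see that these three operators are almost local and that $\|Y'_r\|_{2n}\le C\|V\|_{2n}^2$, uniformly in $r$. The operators $Y$ and $Y_r'$ are self-adjoint and annihilate $\Om$.

\emph{Step 3: the error terms.} Since $X^*\Om=0$, Lemma~\ref{lem-pi}(b) shows that $\|Y\|$ decreases faster than any power of $L$. By Lemma~\ref{lem-pi}(a), $\|Y\|_{2n}$ grows at most polynomially. So $\|Y\|_n\to0$ as $L\to\infty$, by \eqref{interp}.

Next, $(1\otimes(1-Q_r))V'\iota=0$ for every $V'\in\hat\A([-r,r])$. Hence $\|Y'_r\|\le d_r(V)^2$. For fixed $L$, \eqref{interp} gives $\|Y_r'\|_n\to0$ as $r\to\infty$.

We insert \eqref{three} into \eqref{cut}, sum over translates, and estimate the contributions of $Y$ and $Y_r'$ by Lemma~\ref{lem-dom}. Choosing first $L$ and then $r$ large, we get
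\[
\nu(X)^2\le\frac{\mu}{2j_0}+C\sum_B\nu(B)^2,
\]
where $B$ runs over the finitely many $B_k$ belonging to the pairs $(a,b)$. We sum over $X=X_1,\dots,X_{j_0}$ and absorb $\mu/2$ on the left, which is allowed because $\mu<\infty$. With Step 1 this yields, for a finite family of operators $B$,
\begin{equation}\label{pre}
\|\Psi\|^2\le C\sum_B\nu(B)^2.
\end{equation}

\emph{Step 4: the transfers.} We have $B_k(t,x)=\iota^*_{U(t,x)\Phi_k}V(t,x)\iota$, and $\Phi_k\in E(\Si)\hil$. Therefore the transfer of $B_k$ lies within $4\eta$ of $-\Si$. Choose finitely many functions $\chi_i\in C_c^\infty(\Gamma)$, with supports of diameter at most $\eta$, whose sum equals $1$ near $[-\La-1,0]\times\T$. Then $B_k(x)=\sum_i(B_k)_{\chi_i}(x)$ on $\hil_{\La+1}$. Each nonzero $(B_k)_{\chi_i}$ has transfer within $5\eta=\eps$ of a point of $-\Si$. Thus \eqref{pre} gives \eqref{det} for our vectors $\Psi$, after the operators are multiplied by a constant.

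Finally, every vector in $\hil_\La\cap\Om^\perp$ is a limit of vectors in $\D\cap\hil_{\La+1}\cap\Om^\perp$. Inequality \eqref{det} extends to it by Theorem~\ref{thm-bu}.
\end{proof}

\section{Isolated bands}\label{bands}

Below the two-particle threshold, an operator which removes one excitation must leave the ground state behind. The detectors of the previous section then have finite rank in each momentum fiber. This leads to the following description of the spectrum.

\begin{theorem}\label{thm-bands}
Consider a gapped chain, and let $(\la_0,p_0)\in\Si\setminus\Si_2$. There are open intervals $I\ni\la_0$ and $K\ni p_0$, an integer $n\ge1$, and real analytic functions $e_1,\dots,e_n:K\to I$ such that $(H,P)$, restricted to $E(I\times K)\hil$, is unitarily equivalent to multiplication by
\[
\big(\operatorname{diag}(e_1(p),\dots,e_n(p)),\,p\big)\quad\text{on }L^2(K;\C^n).
\]
In particular, $\Si\cap(I\times K)$ is the union of the graphs of the $e_j$.
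\end{theorem}

\begin{proof}
Let $\Delta=I_0\times K_0$ be a compact box around $(\la_0,p_0)$, at positive energies and disjoint from $\Si_2$. Apply Theorem~\ref{thm-det} with $\La=\max I_0$ and $\eps<\dist(\Delta,\Si_2)$. For $\Psi\in E(\Delta)\hil$ the spectral support of $B_i(x)\Psi$ lies within $\eps$ of $\Delta-s_i$, so it does not meet $\Si$. Thus $B_i(x)\Psi\in\C\Om$, and \eqref{det} becomes
\begin{equation}\label{frame}
\|\Psi\|^2\le\sum_i\sum_x|(A_i(x)\Om|\Psi)|^2,\qquad\Psi\in E(\Delta)\hil,
\end{equation}
with $A_i=B_i^*$.

We may assume that the $A_i$ are local. Indeed, let $\chi\in C_c^\infty(\Gamma)$ be supported at positive energies and equal to $1$ on $\Delta$. Then $(A(x)\Om|\Psi)=(A_\chi(x)\Om|\Psi)$, so \eqref{parseval} and \eqref{bessel} give
\[
\sum_x|(A(x)\Om|\Psi)|^2\le C\|A\|_2^2\|\Psi\|^2
\]
for all almost local $A$. It suffices to approximate $2B_i^*$ by local operators in $\|\cdot\|_2$.

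Write $\phi_i=\phi_{A_i}$. By \eqref{parseval}, inequality \eqref{frame} means that for a.e.\ $p\in K_0$
\begin{equation}\label{fiberframe}
\|\psi\|^2\le\sum_i|(\phi_i(p)|\psi)|^2\qquad\text{for all }\psi\in E_p(I_0)\hil(p).
\end{equation}
For $g\in C_c^\infty((0,\infty))$ put $\tau_g(p)=\sum_i(\phi_i(p)|g(H(p))\phi_i(p))$. The Fourier coefficients of this function are $\sum_i\omega([A_i^*,(A_i)_g(x)])$ and decrease rapidly. We take $\tau_g$ to be its continuous version.

Let $\la$ be an interior point of $I_0$ with $(\la,p_0)\in\Si$, and let $g\ge0$ equal $1$ on a neighborhood $I'\subset I_0$ of $\la$. Every neighborhood of $p_0$ contains a set of positive measure on which $E_p(I')\ne0$. On this set $\tau_g(p)\ge1$ a.e., by \eqref{fiberframe}. So $\tau_g(p_0)\ge1$. Using functions $g$ with disjoint supports, we see that the number of such points $\la$ is at most $\tau_{g_0}(p_0)$, for any $g_0\ge0$ which equals $1$ on $I_0$. This number is finite. Since $\Si$ is closed, we can choose open intervals $I\ni\la_0$ and $K\ni p_0$, with $\bar I\times K\subset\Delta$, such that $\partial I\times K$ is disjoint from $\Si$.

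By Lemma~\ref{lem-analytic}, the Hermitian matrices
\[
N(p)_{ij}=(\phi_i(p)|E_p(I)\phi_j(p)),\qquad M(p)_{ij}=(\phi_i(p)|H(p)E_p(I)\phi_j(p))
\]
are real analytic on $K$. By \eqref{fiberframe}, for a.e.\ $p$ the vectors $E_p(I)\phi_i(p)$ span $E_p(I)\hil(p)$, and the nonzero eigenvalues of their Gram matrix $N(p)$ are at least $1$. The latter property holds for all $p\in K$ by continuity. Hence $N(p)$ has constant rank $n$, and its inverse square root $N(p)^{-1/2}$, extended by zero on the kernel, is analytic. We have $n\ge1$ because $(\la_0,p_0)\in\Si$.

The restriction of $H(p)$ to $E_p(I)\hil(p)$ is unitarily equivalent to the analytic Hermitian matrix $N(p)^{-1/2}M(p)N(p)^{-1/2}$, acting on the range of $N(p)$. Rellich's theorem \cite[Section II.6]{Ka} provides analytic eigenvalues $e_j$ and eigenvectors of this matrix. The graphs of the $e_j$ lie in $\Si$ and cannot meet $\partial I\times K$, so the $e_j$ take values in $I$.
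\end{proof}

We call the graphs in Theorem~\ref{thm-bands} the bands of the chain. They are the isolated mass shells of \cite{HM13,BDN16}. Flat bands are not excluded, as a Hamiltonian without coupling between the sites shows.

\begin{corollary}\label{cor}
Every gapped chain has a band whose minimal energy is $m$. All of $\Si\cap\{\la<2m\}$ consists of bands, and $\Si$ is exactly the set of finite sums of points on the bands.
\end{corollary}

\begin{proof}
The first two statements hold because $\Si_2\subset\{\la\ge2m\}$. By induction on the energy, every point of $\Si$ is a finite sum of points of $\Si\setminus\Si_2$.

For the converse it suffices to recall why $\Si_2\subset\Si$. Given $s_1,s_2\in\Si$, choose almost local $B_i^*$ with transfer close to $s_i$ and $B_i^*\Om\ne0$. By almost locality and the Riemann--Lebesgue lemma, $\|B_1^*(x)B_2^*\Om\|\to\|B_1^*\Om\|\|B_2^*\Om\|\ne0$ as $x\to\infty$. Hence there is spectrum arbitrarily close to $s_1+s_2$.
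\end{proof}

The uniqueness of the ground state cannot be dropped. Each of the two pure translation invariant ground states of the Ising chain in a weak nonzero transverse field is gapped, but the excitation spectrum in its GNS representation begins with a continuum of pairs of kinks.

\section{Two-particle scattering}\label{scattering}

Having found the particles, we turn to their collisions. Let $\hil_\cc\subset\Om^\perp$ be the direct integral of the continuous subspaces of the operators $H(p)$. It plays the role of the continuous subspace of the mass operator in a relativistic theory. Its orthogonal complement in $\Om^\perp$ consists of the states which are bound at fixed momentum, whether isolated or embedded. Asymptotic completeness requires that $\hil_\cc$ be spanned by scattering states.

We first construct these states, as in \cite{BDN16}. An open box $I\times K$ at positive energies is called \emph{regular} if it is disjoint from $\Si_2$ and $\Si\cap(I\times K)$ is the graph of a single analytic function $e:K\to I$. Its velocity range is the interval $e'(K)$. A point of $\Si\setminus\Si_2$ is regular if it lies in a regular box; it then has a well-defined velocity. By Theorem~\ref{thm-bands} the remaining points of $\Si\setminus\Si_2$, at which different bands meet, form a countable, relatively closed set.

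A \emph{separated pair} consists of two almost local operators $B_1^*,B_2^*$ whose transfers are compact subsets of regular boxes $I_i\times K_i$ with disjoint velocity ranges. For such a pair we define
\[
J:\ell^2(\Z^2)\to\hil,\qquad JF=\sum_{x,y}F(x,y)B_1^*(x)B_2^*(y)\Om.
\]
The range of $J$ has bounded energy, and $J$ is bounded by two applications of Theorem~\ref{thm-bu}.

Let $p_1,p_2$ be the momenta on $\ell^2(\Z^2)$, with the convention $\hat F=\sum F(x,y)e^{-i(p_1x+p_2y)}$. Choose real $\theta_i\in C_c^\infty(K_i)$ equal to $1$ near the momentum transfer of $B_i^*$, and smooth real functions on $\T$ which agree with the bands $e_i$ near $\supp\theta_i$. We denote the latter by $e_i$ as well, and put
\[
H_0=e_1(p_1)+e_2(p_2),\qquad \theta=\theta_1(p_1)\theta_2(p_2).
\]
Then $J=J\theta$. Finally, let $z=\pm(y-x)$, with the sign of $e_2'(p_2)-e_1'(p_1)$ on $\supp\theta$. Thus the particles move apart where $z>0$ and approach each other where $z<0$.

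\begin{proposition}\label{prop-wave}
For any separated pair the strong limits
\[
J^{\out/\inc}=\lim_{t\to\pm\infty}e^{itH}Je^{-itH_0}
\]
exist. They intertwine $(H_0,p_1+p_2)$ with $(H,P)$, and they satisfy $J^{\out/\inc}=J^{\out/\inc}\theta$. For $R\ge2$
\begin{equation}\label{enss}
\|(J^\out-J)\one(z\ge R)\|+\|(J^\inc-J)\one(z\le-R)\|\le C/R.
\end{equation}
The spectral measures of the vectors in their ranges are absolutely continuous with respect to the Lebesgue measure on $\Gamma$.
\end{proposition}

\begin{proof}
We have $HB_i^*\Om=e_i(P)B_i^*\Om$. Hence the operator $D=(B_1^*)_\chi$ annihilates $\Om$, where $\chi(\la,p)=\la-e_1(p)$ near the transfer of $B_1^*$. A direct computation gives
\[
(HJ-JH_0)F=\sum_{x,y}F(x,y)D(x)B_2^*(y)\Om=\sum_{u}\sum_xF(x,x+u)D_u(x)\Om,
\]
where $D_u=[D,B_2^*(u)]$. The operators $D_u$ have positive energy transfer, so $D_u^*\Om=0$. By almost locality and \eqref{interp}, $\|D_u\|_2$ decreases rapidly in $u$. So \eqref{parseval} and \eqref{bessel} imply
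\[
\|(HJ-JH_0)F\|\le C\|(1+|z|)^{-2}F\|.
\]
Moreover, $HJ-JH_0=(HJ-JH_0)\theta$. By Lemma~\ref{lem-prop} there is $c>0$ such that, for $t\ge0$ and $R\in\R$ with $R+ct\ge2$,
\[
\|(HJ-JH_0)e^{-itH_0}\one(z\ge R)\|\le C(R+ct)^{-2}.
\]
Integration over $t$ gives the existence of $J^\out$ and its part of \eqref{enss}. The incoming case is symmetric, and the intertwining relations follow from the definition. The last statement holds because $(p_1,p_2)\mapsto(e_1(p_1)+e_2(p_2),p_1+p_2)$ is a local diffeomorphism near $\supp\theta$.
\end{proof}

For $F=f_1\otimes f_2$ the vectors $J^{\out/\inc}F$ are the usual Haag--Ruelle states of two particles with distinct velocities. We denote by $\hil_2^{\out/\inc}$ the closed span of the ranges of $J^{\out/\inc}$ over all separated pairs. These subspaces are invariant under $U$, and they are contained in $\hil_\cc$ by Proposition~\ref{prop-wave}.

Suppose that $s=s_1+s_2\notin\Si_3$, with $s_1,s_2\in\Si$. Then neither $s_i$ lies in $\Si_2$. We call $s$ a \emph{threshold} if it has such a decomposition in which one of the $s_i$ is not regular, or both are regular and have the same velocity.

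\begin{lemma}\label{lem-thr}
The set $\mathcal T$ of thresholds is relatively closed in $\Gamma\setminus\Si_3$, and $E(\mathcal T)\hil_\cc=\{0\}$.
\end{lemma}

\begin{proof}
The decompositions of a convergent sequence of thresholds have bounded energy, so they have a convergent subsequence. Closedness follows, since regularity is an open condition in $\Si$ and the velocity is continuous.

For the second statement it suffices to show that for each $p$ only countably many $\la$ satisfy $(\la,p)\in\mathcal T$. The set $\Si\setminus\Si_2$ is covered by countably many analytic graphs, and only countably many of its points are not regular. Decompositions involving such a point therefore contribute countably many $\la$. Every other threshold is a critical value of one of countably many analytic functions $q\mapsto e_1(p-q)+e_2(q)$. Each of these has only countably many critical values.
\end{proof}

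We are now in a position to prove the last main result.

\begin{theorem}\label{thm-ac}
Any gapped chain is asymptotically complete outside the three-particle continuum:
\[
E(\Gamma\setminus\Si_3)\hil_\cc=E(\Gamma\setminus\Si_3)\hil_2^\out=E(\Gamma\setminus\Si_3)\hil_2^\inc.
\]
This covers, in particular, all energies below $3m$.
\end{theorem}

\begin{proof}
We treat the outgoing case. Since $\hil_\cc$ and $\hil_2^\out\subset\hil_\cc$ are invariant under $U$, Lemma~\ref{lem-thr} reduces the claim to the following one: if $\Delta$ is a compact set of positive energies, disjoint from $\Si_3\cup\mathcal T$, and $\Psi\in E(\Delta)\hil_\cc$ is orthogonal to $\hil_2^\out$, then $\Psi=0$.

The pairs $(s,s')\in\Si\times\Si$ with $s+s'\in\Delta$ form a compact set. Each of them consists of regular points with different velocities. By compactness we can choose $0<\eps<m$ such that:
\begin{enumerate}
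\item[(i)] $2\eps<\dist(\Delta,\Si_3)$;
\item[(ii)] if $s,s'\in\Si$ and $\dist(s+s',\Delta)\le2\eps$, then the closed $\eps$-balls around $s$ and $s'$ lie in regular boxes with disjoint velocity ranges.
\end{enumerate}
Let $B_i$, $s_i$ be given by Theorem~\ref{thm-det} for this $\eps$ and for $\La$ larger than all energies in $\Delta$. For $\Phi\in E(\Delta)\hil$ we apply \eqref{det} first to $\Phi$, and then to the components of the vectors $B_i(x)\Phi$ orthogonal to $\Om$. Since $B_j\Om=0$, this gives
\[
\|\Phi\|^2\le\sum_{i,x}|(B_i^*(x)\Om|\Phi)|^2+\sum_{i,j,x,y}\|B_j(y)B_i(x)\Phi\|^2.
\]
By (i), $B_j(y)B_i(x)\Phi\in\C\Om$. This vector vanishes unless $\dist(s_i+s_j,\Delta)\le2\eps$, and in that case $B_i^*,B_j^*$ is a separated pair by (ii). With $\Phi=\Psi_t:=e^{-itH}\Psi$ we arrive at
\begin{equation}\label{twoframe}
\|\Psi\|^2\le\sum_{i}\sum_x|(B_i^*(x)\Om|\Psi_t)|^2+\sum_J\|J^*\Psi_t\|^2,
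\end{equation}
where $J$ runs over the maps of finitely many separated pairs. We will show that the time average of the right-hand side tends to zero.

Let $A$ be almost local with $A^*\Om=0$. We apply Wiener's theorem in each fiber of \eqref{parseval}. By \eqref{bessel} and dominated convergence,
\begin{equation}\label{wiener}
\lim_{\tau\to\infty}\frac1\tau\int_0^\tau dt\sum_x|(A(x)\Om|\Psi_t)|^2=0.
\end{equation}
This takes care of the first sum in \eqref{twoframe}.

For the second sum we split $J^*\Psi_t$ into the regions $|z|<R$, $z\ge R$ and $z\le-R$. The first region contributes finitely many terms of the form \eqref{wiener}, with $A=B_i^*B_j^*(u)$ and $|u|<R$. In the second region we use $(J^\out)^*\Psi_t=0$ and \eqref{enss} to get
\[
\|\one(z\ge R)J^*\Psi_t\|\le C\|\Psi\|/R.
\]
In the third region, \eqref{enss} and the intertwining relation give
\[
\|\one(z\le-R)J^*\Psi_t\|\le C\|\Psi\|/R+\|\one(z\le0)e^{-itH_0}\theta\,(J^\inc)^*\Psi\|.
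\]
The last term tends to zero as $t\to+\infty$, by Lemma~\ref{lem-prop}. Averaging \eqref{twoframe} over $0\le t\le\tau$ and letting $\tau\to\infty$, we obtain $\|\Psi\|^2\le C\|\Psi\|^2/R^2$ for every $R\ge2$. Hence $\Psi=0$.
\end{proof}

Thus outside $\Si_3$ the incoming and outgoing two-particle spaces coincide, which is the unitarity of the two-particle $S$-matrix. Together with the last statement of Proposition~\ref{prop-wave}, the theorem also shows that for a.e.\ $p$ the operator $H(p)$ has no singular continuous spectrum outside the three-particle continuum.

\appendix
\section{Auxiliary lemmas}

\begin{lemma}\label{lem-flip}
There are almost local unitaries $u_{t,x}\in\hat\A$, norm continuous in $t$, such that $S(t,x)=Su_{t,x}$. Each norm $\|u_{t,x}\|_n$ is polynomially bounded in $(t,x)$. Consequently $SS_\chi$ is almost local for every $\chi\in C_c^\infty(\Gamma)$.
\end{lemma}

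\begin{proof}
Let $\hat h=h\otimes1+1\otimes h$. We have $S\hat h(x)S=\hat h(x)$ unless the support of $\hat h(x)$ contains sites on both sides of the cut. Hence $v=\sum_x(S\hat h(x)S-\hat h(x))$ is local. The groups generated by $S\hat HS$ and $\hat H+v$ implement the same automorphisms of $\hat\A$. Since $\hat\A$ acts irreducibly, $S\hat HS=\hat H+v'$, where $v'-v$ is a real constant.

Therefore $S(t,0)=Su_t$ with $u_t=e^{it(\hat H+v')}e^{-it\hat H}$. This unitary solves $\dot u_t=iu_tv'(t,0)$, $u_0=1$. We compare it with the solution in which $v'(t,0)$ is replaced by its conditional expectation onto $\hat\A([-r,r])$. This gives
\[
d_r(u_t)\le2\int_{-|t|}^{|t|}dt'\,d_r(v'(t',0)),
\]
so $\|u_t\|_n\le C_n(1+|t|)^{n+1}$ by \eqref{LR}. Finally, $F_x=SS(x)$ is a unitary in $\hat\A([-|x|,|x|])$, and $u_{t,x}=u_tF_x(t,0)$ has the required properties.
\end{proof}

The next lemma is a lattice version of a classical analyticity argument; cf.\ \cite{BB85}.

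\begin{lemma}\label{lem-analytic}
Let $A,A'$ be local, let $I$ be a bounded open interval with $\bar I\subset(0,\infty)$, and let $K\subset\T$ be open. Suppose that $\partial I\times K$ is disjoint from $\Si$. Then for $l=0,1$ the function
\[
p\mapsto(\phi_A(p)|H(p)^lE_p(I)\phi_{A'}(p))
\]
coincides a.e.\ on $K$ with a real analytic function.
\end{lemma}

\begin{proof}
Put $f(t,x)=\omega([A^*,A'(t,x)])$. The Lieb--Robinson bound gives constants $\beta,v>0$ with $|f(t,x)|\le C\min(1,e^{-\beta(|x|-v|t|)})$. The functions
\[
F_\pm(\zeta,p)=\pm i\sum_x\int_{\mp t>0}dt\,e^{-i\zeta t+ipx}f(t,x)
\]
are therefore analytic for $\pm\im\zeta>v|\im p|$, $|\im p|<\beta$, and they have boundary values in the sense of distributions. The difference of these boundary values is a multiple of the Fourier transform of $f$, which is supported in $\Si\cup(-\Si)$. By the edge-of-the-wedge theorem \cite[Theorem 2-16]{SW}, $F_+$ and $F_-$ extend to a single analytic function $F$ near each point of $\partial I\times K$.

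Let $\gamma$ be the positively oriented circle with diameter $I$. By compactness of $\gamma$, the function
\[
p\mapsto-\frac1{2\pi i}\oint_\gamma\zeta^lF(\zeta,p)\,d\zeta
\]
is analytic near every point of $K$. For a.e.\ real $p$ and all non-real $\zeta$ we have
\[
F(\zeta,p)=(\phi_A(p)|(H(p)-\zeta)^{-1}\phi_{A'}(p))+(\phi_{A'^*}(-p)|(H(-p)+\zeta)^{-1}\phi_{A^*}(-p)).
\]
The second term is analytic for $\operatorname{Re}\zeta>-m$ and does not contribute to the contour integral. The first term gives the function in the statement.
\end{proof}

\begin{lemma}\label{lem-prop}
Let $H_0$, $\theta$ and $z$ be as in Section~\ref{scattering}. There are $c,C>0$ such that for $t\ge0$ and $R\in\R$ with $\varrho:=R+ct\ge2$
\[
\|\one(z\le\varrho/2)\,e^{-itH_0}\theta\,\one(z\ge R)\|\le C\varrho^{-2}.
\]
The same holds with $(e^{-itH_0},z)$ replaced by $(e^{itH_0},-z)$. In particular, $\one(z\le0)e^{-itH_0}\theta\to0$ strongly as $t\to+\infty$.
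\end{lemma}

\begin{proof}
By symmetry assume that $z=y-x$ and $e_2'(p_2)-e_1'(p_1)\ge2c>0$ on $\supp\theta$. At fixed total momentum $p$ the operator $e^{-itH_0}\theta$ has the kernel
\[
k(z,z')=\int_\T\frac{dq}{2\pi}\,e^{iq(z-z')-it(e_1(p-q)+e_2(q))}\,\theta_1(p-q)\theta_2(q).
\]
Let $z\le\varrho/2$ and $z'\ge R$, and put $d=z'-z+2ct$. Then $d\ge\varrho/2+ct$. On the support of the integrand the derivative of the phase has modulus at least $d$, and the higher derivatives are $O(t)=O(d)$. Three integrations by parts give $|k(z,z')|\le Cd^{-3}$, uniformly in $p$. Schur's test yields the bound. Negative times are treated in the same way. The last statement follows because the finitely supported vectors are dense.
\end{proof}

\end{document}
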